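\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\K{\mathbb K}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\J{\mathcal J}
\def\U{\mathcal U}
\def\Ga{\Gamma}
\def\Om{\Omega}
\def\la{\lambda}
\def\si{\sigma}
\def\al{\alpha}
\def\one{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\hol}{hol}
\def\vol{\mathrm{vol}}

\begin{document}

\title{Translation flows and a rational associator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula, valid in all degrees, for an associator with rational coefficients in the algebra of Jacobi diagrams on three strands. This solves a problem from Ohtsuki's list. The formula counts with signs the multi-intersections of a coherent sequence of translation flows of $\R^3$.
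\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Dr1,Dr2} Drinfeld introduced the pentagon and hexagon equations for associators. By the work of Bar-Natan \cite{BN2} and of Le and Murakami \cite{LM}, one solution in the algebra of Jacobi diagrams is enough for computing the Kontsevich integral of every link.

Let $\A_p$ be the completed $\Q$-algebra of Jacobi diagrams on $p$ strands and let $t\in\A_2$ be the chord joining the two strands (see Appendix \ref{basics} for the notation). The equations, for $\Phi\in\A_3$ and $R\in \A_2$, read
\begin{gather}
\Phi^{1,2,34}\,\Phi^{12,3,4}=\Phi^{2,3,4}\,\Phi^{1,23,4}\,\Phi^{1,2,3},\label{pent}\\
\left\{\begin{aligned}
R^{12,3}&=\Phi^{3,1,2}\,R^{1,3}\,(\Phi^{1,3,2})^{-1}R^{2,3}\,\Phi^{1,2,3},\\
R^{1,23}&=(\Phi^{2,3,1})^{-1}R^{1,3}\,\Phi^{2,1,3}\,R^{1,2}\,(\Phi^{1,2,3})^{-1},
\end{aligned}\right.\label{hex}\\
\Phi^{3,2,1}=\Phi^{-1},\qquad R^{2,1}=R,\qquad \varepsilon_i\Phi=1\quad(i=1,2,3).\label{sym}
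\end{gather}
An \emph{associator} is a group-like $\Phi$ which fulfils them with $R=\exp(t/2)$.

The associators for which a formula is known are of analytic origin. The Knizhnik--Zamolodchikov associator has multiple zeta values as coefficients, and the Alekseev--Torossian associator \cite{AT,SW} is made of configuration space integrals; see \cite[Section 2]{Si} for a recent account. Rational associators exist, but they are produced by solving equations one degree after the other \cite{Dr1,Dr2,BN2,LM,APS}. Closed rational expressions have been found after passing to a quotient, by Lieberum for $\mathfrak{gl}(1|1)$ \cite{Li} and by Kurlin in the metabelian case \cite{Ku}. Problem 3.13 of Ohtsuki's list \cite{Oh} asks for a direct combinatorial presentation, in all degrees, of an associator in $\A_3$, in particular of a rational one. In this article we give such a presentation.

The closest earlier work is the perturbative Chern--Simons theory of links. D.~Thurston \cite{Th} explained that the integrals of Bott and Taubes \cite{BT} count graphs whose edges have prescribed generic directions. Poirier proved a rationality theorem for links from this point of view \cite{Po1} and treated braids by means of a connection \cite{Po2}. Lescop \cite{Les2} has developed the theory with numbered edges, each number having its own propagator. For an associator, however, the count depends on the directions. The factors in a product use different sets of directions, so the pentagon becomes a relation between \emph{different} elements. Averaging over the sphere cures this, at the price of coming back to integrals.

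Abbaspour and Laudenbach \cite{AL} met the same difficulty with the $A_\infty$-relations in Morse theory. They define multi-intersections as fiber products of graphs of flows, and they obtain transversality from generic translations. Above all, they draw their perturbations from a single infinite \emph{coherent} sequence: the counts do not change when some terms of the sequence are skipped. We carry this idea over to translation flows of $\R^3$. There the fiber products are vector spaces, and a coherent sequence can be written down.

Let $\K=\Q(a_1,b_1,a_2,b_2,\dots)$ be the field of rational functions, ordered by
\[
1\ll a_1\ll b_1\ll a_2\ll b_2\ll\cdots .
\]
This means that a polynomial has the sign of its leading coefficient for the lexicographic order in which the last variable is compared first.

A \emph{decorated graph} is a finite graph $\Ga$ with trivalent vertices and univalent vertices (the \emph{legs}), every component having a leg, together with the following data:
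\begin{itemize}
\item[1)] for each leg, a \emph{colour} in $\{1,\dots,p\}$;
\item[2)] for each edge $e$, a positive integer $k$, its \emph{label}, and one of the four vectors $w_e=(\pm a_k,\pm b_k)$. Distinct edges have distinct labels.
\end{itemize}
The number of edges is denoted by $E$, and the \emph{degree} is half the number of vertices. As auxiliary data, we orient each edge $e$ from a vertex $e^-$ to a vertex $e^+$, and we order the three half-edges at each trivalent vertex.

Let $z=(z_1,\dots,z_p)$ be points of the plane. We place each vertex $v$ at a point $x_v=(\zeta_v,h_v)$ of $3$-space, where $h_v$ is the height, under the constraint $\zeta_v=z_i$ when $v$ is a leg of colour $i$. A trivalent vertex has three free coordinates, which we match in order with its half-edges, and a leg has one. We list these $2E$ coordinates edge after edge, beginning each edge with its half-edge at $e^-$. Set
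\begin{equation}\label{Fe}
\tau_e=h_{e^+}-h_{e^-},\qquad F_e=(F_e^1,F_e^2)=\zeta_{e^+}-\zeta_{e^-}-\tau_e\,w_e .
\end{equation}

Now let $z(s)$ be one of the two affine paths
\begin{equation}\label{paths}
\begin{array}{ll}
z^\Phi(s)=\bigl((0,0),(s,0),(1,0)\bigr),&0<s<1,\\[2pt]
z^R(s)=\bigl((0,0),(-s,1)\bigr),&-\infty<s<\infty .
\end{array}
\end{equation}
For a connected $\Ga$ and any vertex $v_0$, the equations
\begin{equation}\label{system}
h_{v_0}=0,\qquad F^1_e=0,\ F^2_e=0\quad\text{for every edge }e,
\end{equation}
form a square linear system over $\K$. Its unknowns are $s$, put first, and the $2E$ free coordinates. Let $\delta$ be its determinant. If $\delta\neq0$ and the solution has its $s$ in the range given by (\ref{paths}), set
\[
\sign(\Ga)=-\sgn\Bigl(\delta\prod_e\tau_e\Bigr)\in\{-1,0,1\}.
\]
Otherwise set $\sign(\Ga)=0$. For a non-connected graph, solve one system for each component and multiply the signs. When $\sign(\Ga)\ne0$, attach the legs $\ell$ of colour $i$ to the $i$-th strand, from bottom to top, in the lexicographic order of the pairs $(s,h_\ell)$; these pairs will be seen to be distinct. This yields a Jacobi diagram $[\Ga]$. Define
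\begin{equation}\label{formula}
W(z)=\sum_\Ga\frac{\sign(\Ga)}{8^E\,E!}\,[\Ga],
\end{equation}
where $\Ga$ ranges over the isomorphism classes of decorated graphs whose labels are exactly $1,\dots,E$. The sum is finite in each degree, and the empty graph contributes $1$.

\begin{thm}\label{main}
The series $\Phi=W(z^\Phi)\in\A_3$ and $R=W(z^R)\in\A_2$ are group-like and fulfil {\rm(\ref{pent})}, {\rm(\ref{hex})} and {\rm(\ref{sym})}. All terms of $\Phi$ have even degree, and all terms of $\log R=t/2+\cdots$ have odd degree.
\end{thm}

The normalization $R=\exp(t/2)$ is reached by a substitution of the kind used by Lescop in \cite{Les1}.

\begin{thm}\label{normal}
The series $\beta=2\log R$ is a combination of diagrams having one leg on each strand. Let $\Psi$ be the operator which replaces every chord of a chord diagram with $\beta$. Then
\begin{equation}\label{rat}
\Phi_{\rm rat}=\sum_{k\geq0}(\mathrm{Id}-\Psi)^k\,\Phi
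\end{equation}
is an even associator with rational coefficients. Only the terms with $k<n/2$ contribute in degree $n>0$.
\end{thm}

Each coefficient of $\Phi_{\rm rat}$ is thus a finite expression in signs of determinants, with no integral and no choice of solutions in lower degrees. By the uniqueness theorem of \cite{LM}, the link invariant built from $\Phi_{\rm rat}$ is the Kontsevich integral. Our associator lies in $\A_3$, as in Ohtsuki's problem. We do not claim that it is \emph{horizontal}, that is, a series in $t^{1,2}$ and $t^{2,3}$; a closed formula for a horizontal rational associator is not obtained here.

The paper is arranged as follows.

\smallskip
-- Sections \ref{prelim} and \ref{trans} study the multi-intersections. Each connected one projects onto a hyperplane, its \emph{wall}, in the space of positions of the strands.

-- Section \ref{orient} fixes the orientations.

-- Section \ref{transition} shows that wall crossing defines a flat holonomy, and Section \ref{doubling} computes it when some strands come close to each other.

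-- Section \ref{coherence} uses the skip property for identifying this holonomy with (\ref{formula}).

-- Section \ref{assoc} contains the proofs of both theorems.

\smallskip
Some further devices are borrowed. The cancellations of faces are linear versions of the classical ones \cite{Ko,BT,Po1}. Square-zero labels are used in the manner of \cite{GPS}, and lexicographic perturbations are familiar in computational geometry \cite{EM}.

As an example, let us compute the first terms. For a chord from strand $1$ to strand $2$ with $w_e=(a,b)$, the path $z^R$ gives $\delta=-b$ and $\tau_e=1/b$. Each of the four decorations has sign $+1$, whence $R=1+t/2+\cdots$. For $z^\Phi$, the first contribution comes from the tripod with legs of colours $1,2,3$. Orient its edges towards the center and order them by colour; the diagram is then $-[t^{1,2},t^{2,3}]$. Write their vectors as $c_i(m_i,1)$. One finds
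\[
s=\frac{m_1-m_2}{m_1-m_3},\qquad \delta=c_1c_2c_3(m_1-m_3),\qquad \tau_i=\frac1{c_i(m_1-m_3)} .
\]
The sign is $-1$ if $m_2$ lies between $m_1$ and $m_3$, and $0$ otherwise. The first case occurs for one third of the $3!\,4^3$ decorations. Hence $\Phi=1+\frac1{24}[t^{1,2},t^{2,3}]+\cdots$, as the hexagon demands.

\section{Preliminaries on translation flows}\label{prelim}

We fix an integer $n_0$ and work modulo the diagrams of degree greater than $n_0$. Set $N=3n_0$. The variables $a_1,b_1,\dots,a_N,b_N$ are now replaced with \emph{real numbers which are algebraically independent over $\Q$}. Their sizes play no role before Section \ref{coherence}. All graphs have degree at most $n_0$ and labels at most $N$. Note that a non-empty graph of degree $n$ has fewer than $3n$ edges.

Two graphs are \emph{disjoint} if they have no common label. A subfield of $\R$ is \emph{independent of $\Ga$} if the coordinates of the vectors $w_e$ of $\Ga$ are algebraically independent over it. This holds for $\Q$, and for the field generated by the decorations of any graphs which are disjoint from $\Ga$.

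\begin{para}{\bf Multi-intersections.}
Let $p\geq 2$, let $B=(\R^2)^p$ and let $\C_p\subset B$ be the set of configurations of distinct points. The pairs made of $z\in B$ and of a placement of $\Ga$ form a vector space $X_\Ga=B\oplus\R^{2E}$. We denote by $\pi:X_\Ga\to B$ the projection and by $\one\in X_\Ga$ the vector which raises all vertices by one unit.

The equation $F_e=0$ says that $(x_{e^-},x_{e^+})$ belongs to the graph of the flow of the constant vector field $(w_e,1)$, the elapsed time being $\tau_e$. The \emph{multi-intersection} modelled on $\Ga$ is the fiber product of these graphs:
\[
I_\Ga=\{x\in X_\Ga\mid F_e(x)=0\text{ for every edge }e\}.
\]
\end{para}

All our transversality statements come from the following algebraic form of Sard's theorem.

\begin{lemma}\label{sard}
Let $X\subset X_\Ga$ be a subspace defined over a field $\Bbbk$ independent of $\Ga$, and let $S$ be a set of edges. Assume that some $x\in X$ has $F_e(x)=0$ and $\tau_e(x)\ne0$ for every $e\in S$. Then $(F_e)_{e\in S}:X\to(\R^2)^S$ is onto.
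\end{lemma}

\begin{proof}
Given arbitrary vectors $w'_e\in\R^2$, algebraic independence provides a derivation $\partial$ of the field $\R$ which vanishes on $\Bbbk$ and maps each $w_e$ to $w'_e$. Apply $\partial$ to the coordinates of $x$. The resulting vector lies in $X$, and differentiating $F_e(x)=0$ gives $F_e(\partial x)=\tau_e(x)w'_e$.
\end{proof}

\begin{defn}
The graph $\Ga$ is \emph{realizable} if no $\tau_e$ vanishes identically on $I_\Ga$. A point of $I_\Ga$ is \emph{regular} if no $\tau_e$ vanishes at it and if legs of the same colour have distinct heights.
\end{defn}

A realizable graph has no loop, no multiple edge and no edge joining two legs of the same colour. As the edges are labelled, it has no non-trivial automorphism.

\begin{cor}\label{faces}
If $\Ga$ is realizable, then $\dim I_\Ga=2p$, and the non-regular points form finitely many hyperplanes of $I_\Ga$. These are called the \emph{faces}.
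\end{cor}

\begin{proof}
Lemma \ref{sard} for $X=X_\Ga$ gives the dimension. If $I_\Ga$ were contained in a hyperplane $\{h_\ell=h_{\ell'}\}$, the same lemma for this hyperplane would give the dimension $2p-1$.
\end{proof}

\begin{para}{\bf Weights.}\label{weights}
Let $\U=\Q[u_1,\dots,u_N]/(u_1^2,\dots,u_N^2)$ and $\si=u_1+\dots+u_N$. Let $\U_{\le m}$ be the span of the monomials of degree at most $m$, and $\A_{p,n}$ the degree $n$ part of $\A_p$. We use the truncated algebra and the two-sided ideal
\[
\Lambda=\bigoplus_{0\le n\le n_0}\A_{p,n}\otimes\U_{\le3n},\qquad
\J=\bigoplus_{1\le n\le n_0}\A_{p,n}\otimes(1-\si)\,\U_{\le 3n-1}.
\]
At a regular point $x\in I_\Ga$ the heights order the legs on each strand, which defines a Jacobi diagram $[\Ga,x]$. Let $u_\Ga$ be the product of the $u_k$ over the labels of $\Ga$. The \emph{weight} of $x$ is
\[
c_\Ga(x)=8^{-E}\Bigl(\prod_e\sgn\tau_e(x)\Bigr)\,[\Ga,x]\,u_\Ga\in\Lambda .
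\]
It is locally constant, and invariant under translations and positive dilations. The product of the weights of two non-disjoint graphs is zero.
\end{para}

\section{Transversality and walls}\label{trans}

\begin{para}{\bf Clusters.}
Let $\Ga$ be realizable and let $x\in I_\Ga$. An edge is \emph{collapsed} if $\tau_e(x)=0$, and \emph{visible} otherwise. Call two vertices \emph{linked} if they are the ends of a collapsed edge, or if they are two legs placed at the same point of $\R^3$. The \emph{clusters} of $x$ are the classes of the equivalence relation which is so generated. For a cluster $C$, let $\nu_C$ be the number of visible edges having an end in $C$. Set $d_C=1$ if $C$ contains a leg and $d_C=3$ otherwise. The \emph{defect} of $C$ is $m_C=\nu_C-d_C$. It vanishes for a single vertex.
\end{para}

\begin{lemma}\label{defect}
Let $C$ be a cluster with at least two vertices whose legs, if any, have the same colour.

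\noindent{\rm 1)} We have $m_C\geq1$.

\noindent{\rm 2)} If $m_C=1$ and $C$ has at least three vertices, then every visible edge which meets $C$ does so at a trivalent vertex whose two other edges are collapsed.
\end{lemma}

\begin{proof}
Consider the placements of the vertices of $C$ with the legs on the vertical axis. Let $Y$ be the space of those which solve the equations of the edges inside $C$. After a horizontal translation, a regular point of $I_\Ga$ restricts to an element $y\in Y$ at which any two linked vertices are apart. By Lemma \ref{sard} the equations of $Y$ are independent. Since coordinates correspond to half-edges, $\dim Y=\nu_C$. Now $Y$ contains $y$ and the $d_C$-dimensional space of constant placements. This proves 1).

For 2), suppose that $v\in C$ is either a leg with a visible edge or a trivalent vertex with only one collapsed edge. Then $v$ can be moved alone, vertically in the first case and along that edge in the second. Since $m_C=1$, this motion and the constants span $Y$. So $y$ is constant on $C\smallsetminus\{v\}$. But this set has at least two elements and is still connected by links, a contradiction.
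\end{proof}

In particular, \emph{if $\Ga$ is connected and $x$ has at least two clusters, then no defect is negative}. Indeed, a cluster with legs then has $\nu_C\geq1=d_C$.

\begin{prop}\label{dim}{\bf (Dimension formula)}
Let $V\subset B$ be a subspace defined over a field independent of $\Ga$ and containing $z=\pi(x)$. Assume that each equality $z_i=z_j$ satisfied by $z$ holds on the whole of $V$. Let $X_x\subset\pi^{-1}(V)$ be the space of placements which are constant on every cluster of $x$. Then the equations of the visible edges are independent on $X_x$, and
\begin{equation}\label{dimension}
\dim(I_\Ga\cap X_x)=\dim V-\sum_C m_C .
\end{equation}
\end{prop}

\begin{proof}
We have $\dim X_x=\dim V+\sum d_C$. The equations of the collapsed edges vanish on $X_x$. Those of the visible edges are $\sum\nu_C$ in number, and Lemma \ref{sard} applies to them.
\end{proof}

For a connected graph, let $D_\Ga(z)$ be the determinant of the linear map
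\[
\R\oplus\R^{2E}\to\R\oplus\R^{2E},\qquad(\la,y)\mapsto\bigl(h_{v_0}(y),(F_e(\la z,y))_e\bigr).
\]
It is linear in $z$. It does not depend on $v_0$, because $F_e(\one)=0$ and $h_{v_0}(\one)=1$. The determinant of the system (\ref{system}) is $\delta=\frac{d}{ds}D_\Ga(z(s))$.

\begin{prop}\label{walls}
Let $\Ga$ be connected and realizable.

\noindent{\rm 1)} The kernel of $\pi|_{I_\Ga}$ is $\R\one$. Hence $H_\Ga=\pi(I_\Ga)$ is a hyperplane of $B$, with equation $D_\Ga=0$. It is called the \emph{wall} of $\Ga$.

\noindent{\rm 2)} If $z\in H_\Ga$ has its coordinates in a field independent of $\Ga$, then $z_i$ is the same point for all the colours $i$ occurring in $\Ga$.

\noindent{\rm 3)} If $x\in I_\Ga$ and $\pi(x)$ is a point of $\C_p$ lying on a rational affine line, then $x$ is regular.
\end{prop}

\begin{proof}
1) Let $x$ be in the kernel and take $V=0$. If there were two clusters, the right hand side of (\ref{dimension}) would be at most $0$, whereas $\one\in I_\Ga\cap X_x$. So there is one cluster, and $x\in\R\one$.

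2) Take $V=\R z$ and $x\in I_\Ga$ above $z$. If the conclusion fails, there are at least two clusters and the dimension (\ref{dimension}) is at most $1$. But $\one$ and $x$ are independent.

3) Take for $V$ the linear span of the line, so that $\dim V\le2$. No cluster contains two colours. As $\one$ and $x$ are independent, (\ref{dimension}) and Lemma \ref{defect} force every cluster to be a single vertex.
\end{proof}

Conversely to 2), the wall contains every $z$ which is constant on the colours of $\Ga$: place all the vertices at one point. Therefore $\Ga$ has at least two colours, and $D_\Ga$ depends only on the differences $z_i-z_j$ for these colours. The next statement follows from 2), since the points with coordinates in $\Bbbk$ are dense in a subspace defined over $\Bbbk$.

\begin{cor}\label{independent}
A subspace of $B$ which meets $\C_p$ and is defined over a field independent of $\Ga$ is not contained in $H_\Ga$.\qed
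\end{cor}

\section{Orientations}\label{orient}

\begin{para}{\bf Orienting a multi-intersection.}
Orientations are written as exterior forms, up to positive factors. Let $\vol_\Ga$ be the product of the differentials of the free coordinates, in the order given in the introduction. Set $\Om_\Ga=\bigwedge_e dF^1_e\wedge dF^2_e$. Both forms have even degree and are insensitive to the order of the edges.

Reversing an edge changes the signs of $\vol_\Ga$ and $\tau_e$, but not that of $\Om_\Ga$. Exchanging two half-edges at a vertex changes the signs of $\vol_\Ga$ and of the Jacobi diagram. In both cases $D_\Ga$ and $c_\Ga$ change sign together. Hence neither (\ref{formula}) nor the holonomy defined below depends on the auxiliary data.

Let $V'\subset B$ be an oriented subspace such that $I=I_\Ga\cap\pi^{-1}(V')$ has the same dimension as $V'$. We orient $I$ by the rule
\begin{equation}\label{orI}
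\Om_\Ga\wedge or(I)=or(V')\wedge\vol_\Ga .
\end{equation}
Assume that $\Ga$ is connected and realizable, and set $\theta=dh_{v_0}$. By the definition of $D_\Ga$,
\begin{equation}\label{thetaOm}
\theta\wedge\Om_\Ga=dD_\Ga\wedge\vol_\Ga+(\text{terms with at least two factors from }B).
\end{equation}
If $V'\not\subset H_\Ga$, it follows that
\begin{equation}\label{orH}
or(I)=\theta\wedge or(H_\Ga\cap V'),\quad\text{where}\quad dD_\Ga\wedge or(H_\Ga\cap V')=or(V').
\end{equation}
\end{para}

\begin{para}{\bf The parallelogram move.}\label{setting}
This is Kontsevich's involution \cite{Ko}. Let $\Ga$, $x$, $V$ and $X_x$ be as in Proposition \ref{dim}, and let $V'\supset V$ and $I$ be as in (\ref{orI}). We make three assumptions:
\begin{itemize}
\item $P=I_\Ga\cap X_x$ is a hyperplane of $I$;
\item $I$ contains a regular point;
\item some trivalent vertex $v$ has exactly two collapsed edges $e_1$ and $e_2$.
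\end{itemize}
Any $\tau_e$, or any difference of heights of two legs of the same colour, which vanishes at $x$ vanishes on $P$. So, near $x$, the weight is defined and constant on each side of $P$ in $I$. Let $\Ga'$ be obtained from $\Ga$ by exchanging the decorations of $e_1$ and $e_2$, and set $I'=I_{\Ga'}\cap\pi^{-1}(V')$.
\end{para}

\begin{lemma}\label{parallelogram}
The graph $\Ga'$ is realizable. There is an orientation reversing isomorphism $\varphi:I\to I'$ which is the identity on $P$, satisfies $\pi\varphi\equiv\pi$ modulo $V$, and preserves the weights near $x$.
\end{lemma}

\begin{proof}
Orient $e_1$ from a vertex $v_1$ to $v$, and $e_2$ from $v$ to a vertex $v_2$. Let $\iota$ be the involution of $\pi^{-1}(V')$ which replaces $x_v$ with $x_{v_1}+x_{v_2}-x_v$. It has determinant $-1$, it is the identity on $X_x$, and it exchanges the vectors $x_{e^+}-x_{e^-}$ of the edges $e_1$ and $e_2$.

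Let $Y$ and $Y'$ be the subspaces of $\pi^{-1}(V')$ cut out by the equations of the collapsed edges of $\Ga$ and $\Ga'$ respectively, oriented as in (\ref{orI}). The involution $\iota$ carries one set of equations to the other, up to the exchange of two blocks of size two. So $\iota:Y\to Y'$ reverses the orientation.

Let $F$ and $F'$ collect the equations of the visible edges of $\Ga$ and $\Ga'$. They agree on $X_x$, and they are onto there by Proposition \ref{dim}. Write $I=P\oplus\R\xi$. This surjectivity gives $Y=X_x\oplus\R\xi$, and it provides $\xi'\in\iota\xi+X_x$ with $F'(\xi')=0$. Define $\varphi:Y\to Y'$ to be the identity on $X_x$ and to map $\xi$ to $\xi'$. It differs from $\iota$ by a transvection, and $F'\varphi=F$. Thus it maps $I$ onto $I'$, reversing the orientation.

The times of the collapsed edges and the differences of heights of legs inside a cluster vanish on $X_x$. Hence they take at $\varphi(y)$ the same values as at $\iota(y)$, namely their values at $y$ with $\tau_{e_1}$ and $\tau_{e_2}$ exchanged. The other quantities entering the weight do not vanish at $x=\varphi(x)$. The remaining assertions follow.
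\end{proof}

\section{Transition and flatness}\label{transition}

\begin{defn}
A polygonal path $\gamma$ in $\C_p$ is \emph{admissible} if its vertices lie on no wall, if it meets each wall only under regular points, and if it never meets the walls of two disjoint graphs simultaneously. Its \emph{holonomy} is
\begin{equation}\label{holonomy}
\hol(\gamma)=\prod\,(1\pm c_\Ga)\in\Lambda .
\end{equation}
There is one factor for each connected realizable $\Ga$ and each crossing of $H_\Ga$. The weight is taken above the crossing point, the sign is $+$ when $D_\Ga$ decreases, and later factors stand on the left.
\end{defn}

The weights of simultaneous crossings have zero products, so their order is irrelevant. For the same reason the holonomy is stable under small perturbations of $\gamma$. It is multiplicative, and the reversed path has the inverse holonomy.

\emph{Every polygonal path in $\C_p$ with rational vertices is admissible.} The first two conditions are items 2) and 3) of Proposition \ref{walls}. The third one follows from item 2), because a crossing point with $H_\Ga$ has its coordinates in the field generated by the decoration of $\Ga$.

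\begin{prop}\label{flat}
Two admissible paths which are homotopic in $\C_p$, with fixed ends, have the same holonomy modulo $\J$.
\end{prop}

The proof takes up the rest of this section. There are finitely many subspaces of codimension two in $B$ which are intersections of two walls or projections of faces of connected graphs. By general position it is enough to treat a small loop $\gamma$ around one of them, say $L$, at a generic point $z_0\in L\cap\C_p$. Orient the transverse plane so that $\gamma$ is counterclockwise. Orient $L$ so that this plane followed by $L$ gives the orientation of $B$.

\begin{para}{\bf Jumps.}
A \emph{face over $L$} is a pair $(\Ga,P)$, where $\Ga$ is a realizable graph with one or two components and $P$ is a face of $I_\Ga$ with $\pi(P)=L$. Since $\dim P=2p-1$, the kernel of $\pi|_P$ is $\R\one$. We orient $P$ by $\theta\wedge or(L)$, where $\theta$ is the differential of the height of any vertex. Choose an equation $g$ of $P$ such that $or(I_\Ga)=dg\wedge or(P)$. The \emph{jump} is
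\[
j(\Ga,P)=c_\Ga|_{g>0}-c_\Ga|_{g<0},
\]
the weights being taken near a point of $P$ above $z_0$.
\end{para}

\begin{lemma}\label{loop}
We have $\hol(\gamma)=1-\sum j(\Ga,P)$, the sum being taken over the faces over $L$.
\end{lemma}

\begin{proof}
The loop crosses twice each wall containing $L$, and no other wall. In the expansion of (\ref{holonomy}), only products of pairwise disjoint graphs survive.

Consider the terms with one graph $\Ga$. Choose a linear form $g$ on $B/L$ such that $(D_\Ga,g)$ are positive coordinates. Along $\gamma$, the function $D_\Ga$ decreases where $g>0$ and increases where $g<0$. The contribution is therefore $c_\Ga|_{g>0}-c_\Ga|_{g<0}$. It vanishes unless the preimage $P$ of $L$ in $I_\Ga$ is a face. In that case it equals $-j(\Ga,P)$, because (\ref{orH}) gives $or(I_\Ga)=\theta\wedge dg\wedge or(L)=-dg\wedge or(P)$.

Now let $\Ga_1$ and $\Ga_2$ be disjoint, with walls containing $L$. Corollary \ref{independent} has three consequences. First, the two walls are distinct, so $L$ is their intersection. Second, $L$ lies in the wall of no graph disjoint from both, so there is no term with three factors. Third, $L$ is not the projection of a face of $\Ga_1$ or $\Ga_2$. Thus their weights $c_1$, $c_2$ are constant near $z_0$, and $\Ga=\Ga_1\sqcup\Ga_2$ is realizable. Every two-component graph having a face over $L$ arises in this way.

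Number the components so that $(D_{\Ga_1},D_{\Ga_2})$ are positive coordinates. Their joint contribution is the quadratic part of $(1+c_2)(1+c_1)(1-c_2)(1-c_1)$, which is $c_2c_1-c_1c_2$; a cyclic permutation of the factors gives the same result. Let $\theta_i$ be the differential of a height in $\Ga_i$. By (\ref{orI}) and (\ref{thetaOm}),
\[
or(I_\Ga)=\theta_1\wedge\theta_2\wedge or(L)=(\theta_1-\theta_2)\wedge\theta_2\wedge or(L).
\]
Above $z_0$, slide $\Ga_1$ vertically from far below $\Ga_2$ to far above it. Each face of $\Ga$ over $L$ is crossed once, in the positive direction. Hence the jumps add up to $c_1c_2-c_2c_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We have to show that the sum of the jumps lies in $\J$. Let $(\Ga,P)$ be a face over $L$ and let $x\in P$ lie above $z_0$. Apply Proposition \ref{dim} with $V=B$. As $z_0$ is generic, $P=I_\Ga\cap X_x$, so the defects add up to $1$. No cluster contains two colours. By Lemma \ref{defect}, exactly one cluster $C$ is not a single vertex, and $m_C=1$.

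\smallskip
\noindent{\sc Type A:} \emph{$C$ has at least three vertices.} Take the visible edge of least label which meets $C$, and let $v$ be its end in $C$. By Lemma \ref{defect} we are in the setting of \ref{setting}, with $V'=B$. Lemma \ref{parallelogram} yields a face $(\Ga',P)$ with the same cluster, the same vertex $v$ and the opposite jump. This correspondence is an involution, so the faces of type A contribute zero.

\smallskip
In the remaining cases $C$ has two vertices. Shrinking $C$ to a vertex $q$ gives a graph $Q$, which is connected because $\pi|_P$ has a one-dimensional kernel. It has no loop and no multiple edge, hence no automorphism. We write $X_Q$ for $X_x$. Either $q$ is a vertex of valency four, or it is a vertex of valency two lying on a strand.

In the first case a \emph{resolution} of $Q$ replaces $q$ with two trivalent vertices joined by a new edge $e$. In the second case it replaces $q$ either with a trivalent vertex joined to a leg by a new edge $e$, or with two legs. The new edge may have any decoration whose label does not occur in $Q$. Let $g$ be $\tau_e$, or the difference of the heights of the two legs. Then $X_Q$ is the hyperplane $g=0$ in the space $\{F_e=0\}$, or in the whole space when there is no new edge. The equations of $Q$ are independent on $X_Q$. Hence \emph{every} resolution is realizable and has $P$ as a face, with equation $g$.

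We add up the jumps of the resolutions of a given $Q$. Let $c_Q$ be the product of the factors $\frac18\sgn(\tau_e)u_k$ attached to the edges of $Q$. The factor attached to a new edge jumps by $u_k/4$. After summation over the four vectors and the free labels, it multiplies $c_Q$ by $\si$.

For comparing the orientations, set $\Theta=dg$ if there is no new edge, and otherwise
\[
\Theta=dF^1_e\wedge dF^2_e\wedge d\tau_e=d^3(x_{e^+}-x_{e^-}),
\]
where $d^3$ denotes the volume form of $\R^3$. A resolution $\Ga$ orients $X_Q$ by $\Theta\wedge or(X_Q)=or(B)\wedge\vol_\Ga$. By (\ref{orI}), the orientation $o$ of $P$ with $dg\wedge o=or(I_\Ga)$ satisfies $\Om_Q\wedge o=or(X_Q)$. So it is enough to compare the orientations of $X_Q$. Below, $\mu$ stands for the product, with a suitable sign, of the differentials of the free coordinates away from $q$.

\smallskip
\noindent{\sc Type B:} \emph{$q$ has four half-edges $\al_1,\dots,\al_4$.} Let $e$ go from a vertex $v$ with half-edges $(\al_1,\al_2,e)$ to a vertex $v'$ with half-edges $(e,\al_3,\al_4)$. Then $\vol_\Ga=d^3x_v\wedge d^3x_{v'}\wedge\mu$. The two other shapes are obtained by permuting $\al_1,\al_2,\al_3$ cyclically. These permutations are even, so the same formula holds with the same $\mu$, and the three orientations agree. The total is $\pm\si c_Q$ times the sum of the three diagrams. It vanishes by the IHX relation.

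\smallskip
\noindent{\sc Type C:} \emph{$q$ lies on a strand and has two half-edges $\al_1,\al_2$.} For the resolution with two legs, of heights $h_1$ and $h_2$, take $g=h_1-h_2$. We have
\[
\vol_\Ga=dh_1\wedge dh_2\wedge\mu,\qquad or(X_Q)=or(B)\wedge dh_q\wedge\mu .
\]
For the other resolutions, let $e$ go from the leg $\ell$ to a vertex $v$ with half-edges $(\al_1,\al_2,e)$. With the same $\mu$, we have
\[
\vol_\Ga=dh_\ell\wedge d^3x_v\wedge\mu,\qquad or(X_Q)=-\,or(B)\wedge dh_q\wedge\mu .
\]
In the notation of the STU relation (\ref{STU}), the total is
\[
\pm\, c_Q\,(T_{12}-T_{21}-\si S)=\pm\,(1-\si)\,c_Q\,S .
\]
If $n$ is the degree of $S$, then $Q$ has fewer than $3n$ edges. So this element belongs to $\J$.
\end{proof}

\section{Doubling a strand}\label{doubling}

Let $\gamma$ be a polygonal path in $\C_p$ with rational vertices, and let $\la>0$ be a small enough rational number. There are two ways of making a path in $\C_{p+1}$ from these data.

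\begin{prop}\label{far}
Shrink $\gamma$ by the factor $\la$ and add a motionless point at $(1,0)$ or at $(-1,0)$. The holonomy of the new path is $\hol(\gamma)$ with an empty strand added.
\end{prop}

\begin{proof}
A connected realizable graph which uses the new colour also uses an old one. As $\la\to0$, the whole path tends to one rational point of $B$. By Proposition \ref{walls}, this point is not on the wall of such a graph. The other graphs contribute as they do for $\gamma$.
\end{proof}

\begin{prop}\label{cable}
Replace the point $z_i$ with the two points $z_i$ and $z_i+(\la,0)$ all along $\gamma$. The holonomy of the new path is obtained from $\hol(\gamma)$ by doubling the $i$-th strand.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is a segment. Denote the new path by $z^\la(s)$, $0\le s\le1$, and the two new colours by $i'$ and $i''$. Let $\Ga$ be connected and realizable. If it has no other colour than $i'$ and $i''$, then $D_\Ga$ is constant along $z^\la$ and there is no crossing. We discard these graphs.

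For the other graphs, Proposition \ref{walls} shows that $D_\Ga$ does not vanish at the ends of the limit segment $z^0$. So $z^\la$ crosses $H_\Ga$ if and only if $z^0$ does, at some time $s_\Ga$, and the signs of the two crossings agree. The same proposition shows that disjoint graphs have distinct times $s_\Ga$. Therefore
\begin{equation}\label{grouped}
\hol(z^\la)=\prod_s\Bigl(1+\sum_{s_\Ga=s}\pm\, c_\Ga\Bigr),
\end{equation}
where $c_\Ga$ is the weight at the crossing with $z^\la$.

Let $x\in I_\Ga$ lie above $z^0(s_\Ga)$ and let $V$ be the rational plane spanned by the segment $z^0$. There are at least two clusters, and $I_\Ga\cap X_x$ contains $\one$ and $x$. By (\ref{dimension}) all the defects vanish, and $P=I_\Ga\cap X_x$ is spanned by $\one$ and $x$.

\smallskip
\noindent{\sc Case 1:} \emph{every cluster is a single vertex.} Merging the colours $i'$ and $i''$ gives a realizable graph $\bar\Ga$, for which $x$ is a regular point above $\gamma(s_\Ga)$. Moreover $D_\Ga(z^0(s))=D_{\bar\Ga}(\gamma(s))$. Conversely, if $\gamma$ crosses the wall of a graph $\bar\Ga$, every distribution of its legs of colour $i$ between $i'$ and $i''$ gives a graph belonging to Case 1. Together these graphs contribute the double of $\pm c_{\bar\Ga}$.

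\smallskip
\noindent{\sc Case 2:} \emph{some cluster $C$ has several vertices.} By Lemma \ref{defect} it contains legs of both colours $i'$ and $i''$, and $\nu_C=1$. Its visible edge does not meet $C$ at a leg, since the rest of $C$ would then be disconnected from that edge. So it meets $C$ at a trivalent vertex $v$ with two collapsed edges. Two such clusters cannot share their visible edge, because they would then exhaust $\Ga$, which has a third colour. Choose the cluster whose visible edge has the least label.

Let $V'$ be the three-dimensional space spanned by all the segments $z^\la$. The space $I=I_\Ga\cap\pi^{-1}(V')$ has dimension three. It contains regular points, since $z^\la$ is admissible. So Lemma \ref{parallelogram} applies and gives a graph $\Ga'$, with the same point $x$, the same time $s_\Ga$ and the same clusters. The map $\Ga\mapsto\Ga'$ is an involution of the graphs belonging to Case 2.

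As $\pi\varphi\equiv\pi$ modulo $V$, the isomorphism $\varphi$ preserves the side $\la>0$ of $P$. Hence $c_{\Ga'}=c_\Ga$. Let $\xi\in I$ be on this side, and let $\dot z\in V$ be the velocity of $z^0$. By (\ref{orH}), the sign of the basis $(\one,x,\xi)$ of $I$ is the sign of $D_\Ga(\dot z)$ multiplied by the sign of the basis $(\dot z,\pi x,\pi\xi)$ of $V'$. The last factor is unchanged when $\xi$ is replaced with $\varphi\xi$. Since $\varphi$ reverses the orientation, $D_\Ga(\dot z)$ and $D_{\Ga'}(\dot z)$ have opposite signs. Thus $\Ga$ and $\Ga'$ cancel in (\ref{grouped}).
\end{proof}

\section{Coherence}\label{coherence}

Up to now the holonomy remembers which labels have been used, and the ideal $\J$ mixes different sets of labels. The labels are removed thanks to the following analogue of the skip property of \cite{AL}.

\begin{lemma}\label{skip}{\bf (Skip property)}
The sign and the diagram which were attached to a decorated graph in the introduction are unchanged when its labels are modified by an increasing injection.
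\end{lemma}

\begin{proof}
For $k_1<\dots<k_E$, the substitution $(a_j,b_j)\mapsto(a_{k_j},b_{k_j})$ preserves the lexicographic order of the monomials. So it is an increasing embedding of the field $\Q(a_1,\dots,b_E)$ into $\K$. It carries the systems (\ref{system}), their determinants and their solutions to those of the relabelled graph.
\end{proof}

\begin{para}{\bf Choice of the flows.}
Consider the two paths (\ref{paths}) and all the graphs of degree at most $n_0$ with labels at most $N$. Their signs and diagrams depend on the signs of finitely many polynomials in $a_1,\dots,b_N$. Choose the real numbers $a_1,b_1,\dots,a_N,b_N$ one after the other, each being transcendental over the preceding ones and large enough. Then each of these polynomials has the same sign in $\R$ as in $\K$. We keep this choice from now on.

The paths (\ref{paths}) are defined on open intervals, but each of them crosses a given wall at most once. So they have a holonomy, which is that of any large enough rational subsegment.
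\end{para}

\begin{prop}\label{coherent}
{\rm 1)} The algebra map $\bigoplus_{n\le n_0}\A_{p,n}\to\Lambda/\J$ is injective.

\noindent{\rm 2)} For $z=z^\Phi$ or $z^R$, we have $\hol(z)\equiv W(z)$ modulo $\J$.

\noindent{\rm 3)} The series $W(z)$ is group-like.
\end{prop}

\begin{proof}
1) Let $\langle\,\cdot\,\rangle$ be the linear form on $\U$ whose value on each square-free monomial of degree $m$ is $(N-m)!/N!$. If $u$ is such a monomial and $m<N$, then $\si u$ is a sum of $N-m$ monomials of degree $m+1$, so $\langle\si u\rangle=\langle u\rangle$. Thus this form kills $\J$, and $\langle\si^m\rangle=1$ for $0\le m\le N$.

2) A connected graph has a non-zero sign exactly when it is realizable and its wall is crossed by $z$. In that case its factor in (\ref{holonomy}) is $1+8^{-E}\sign(\Ga)[\Ga]u_\Ga$. By admissibility, disjoint components have distinct parameters $s$, and legs of one colour in one component have distinct heights. This justifies the definition of $[\Ga]$ in the introduction. Expanding the product, we get
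\[
\hol(z)=\sum_\Ga 8^{-E}\sign(\Ga)\,[\Ga]\,u_\Ga ,
\]
where $\Ga$ is no longer connected and its set of labels is any subset of $\{1,\dots,N\}$. By Lemma \ref{skip}, all the monomials of degree $E$ have the same coefficient. The sum of these monomials is $\si^E/E!$. Hence
\begin{equation}\label{sigma}
\hol(z)=\sum_\Ga\frac{\sign(\Ga)}{8^E\,E!}\,[\Ga]\,\si^E,
\end{equation}
where now the labels are $1,\dots,E$. Since $1-\si^E\in(1-\si)\,\U_{\le E-1}$, this is congruent to $W(z)$.

3) A connected diagram is primitive and $u_\Ga^2=0$. So every factor of (\ref{holonomy}) is group-like over the ring $\U$, and the same holds for (\ref{sigma}) up to the total degree $n_0$. Both sides of this identity are polynomials of degree at most $N$ in $\si$. Applying $\langle\,\cdot\,\rangle$ replaces $\si$ with $1$, and $n_0$ is arbitrary.
\end{proof}

\begin{remark}
The sign of $\delta$ can be read on the graph. Let $(\xi,\eta,\tau)$ be the coordinates of $x_{e^+}-x_{e^-}$ and let $w_e=(a,b)$. Then
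\[
dF^1_e\wedge dF^2_e=d\xi\wedge d\eta+a\,d\eta\wedge d\tau+b\,d\tau\wedge d\xi .
\]
So the coefficient of each monomial in $\delta$ is, up to sign, a product of three minors of incidence matrices, and it equals $0$ or $\pm1$. The monomials which occur correspond to triples of spanning trees covering every edge exactly twice. The three graphs are $\Ga$ itself, $\Ga$ with all its legs merged, and $\Ga$ with the legs of colour $2$ merged into one vertex and the other legs into another. The order of $\K$ selects the lexicographically last triple.
\end{remark}

\section{The associator}\label{assoc}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{coherent}, it is enough to prove the identities modulo $\J$ for $\hat\Phi=\hol(z^\Phi)$ and $\hat R=\hol(z^R)$, and this for every $n_0$. Note that $\J$ is respected by doubling, adding, deleting and permuting strands. Since walls and weights are invariant under positive dilations, $\hat R$ is also the holonomy of the polygonal half-turn $\gamma_R$ in which $z_1=0$ and $z_2$ passes through $(1,0)$, $(0,1)$ and $(-1,0)$.

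\smallskip
\noindent{\sc Base points.} Consider a completely parenthesized ordering of the $p$ colours. Its \emph{zone} is the convex set of configurations on the first axis, in that order, in which each bracket has a diameter less than $\la_0$ times that of the next larger bracket. For $\la_0$ small enough, no zone meets a wall. Indeed, keep only the points whose colours occur in a given graph, and normalize them so that the extreme ones are $0$ and $1$. The result is close to a non-constant configuration with values in $\{0,1\}$, which is off the wall by Proposition \ref{walls}. So the holonomy between two zones does not depend on the end points chosen in them.

\smallskip
\noindent{\sc Pentagon.} By Propositions \ref{far} and \ref{cable}, the five reassociations of the word $1234$ are represented by paths on the first axis whose holonomies are the five factors of (\ref{pent}), with $\hat\Phi$ in place of $\Phi$. The two sides of (\ref{pent}) correspond to two paths from the zone $((12)3)4$ to the zone $1(2(34))$. Both stay in the convex set $z_1<z_2<z_3<z_4$, and Proposition \ref{flat} applies.

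\smallskip
\noindent{\sc Hexagons.} The path $\gamma_R$ with its first point doubled goes from $(12)3$ to $3(12)$, and its holonomy is $\hat R^{12,3}$. It is the same braid as the composite
\[
(12)3\to1(23)\to1(32)\to(13)2\to(31)2\to3(12),
\]
where the second and fourth arrows are small counterclockwise half-turns. By Proposition \ref{far}, the holonomy of this composite is the right hand side of the first hexagon. The second hexagon comes in the same way from doubling the second point and from
\[
1(23)\to(12)3\to(21)3\to2(13)\to2(31)\to(23)1 .
\]

\smallskip
\noindent{\sc Symmetries.} Let $\rho$ be a diagonal $2\times2$ matrix with entries $\pm1$. Apply it to all the $z_i$, $\zeta_v$ and $w_e$. This permutes the decorated graphs and preserves the weights. For a graph of degree $n$ with $T$ trivalent vertices we have $E=T+n$, and $D_\Ga$ is multiplied by $(\det\rho)^{E+T}=(\det\rho)^n$. Thus $\hol(\rho\gamma)$ is obtained from $\hol(\gamma)$ by multiplying the degree $n$ part by $(\det\rho)^n$.

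Take $\rho=-\mathrm{Id}$. Up to translation, $-z^\Phi$ is $z^\Phi$ run backwards with the colours $1$ and $3$ exchanged, and $-\gamma_R$ is $\gamma_R$ with its colours exchanged. This gives $\Phi^{3,2,1}=\Phi^{-1}$ and $R^{2,1}=R$. Now take the reflection in the first axis. It fixes $z^\Phi$ and carries $\gamma_R$ to the reverse of $-\gamma_R$. So $\Phi$ is even and $\log R$ is odd. The term $t/2$ was computed in the introduction.

Finally, along $z^\Phi$ the difference of any two points is only multiplied by a positive number. So the wall of a graph which misses one colour is never crossed, and $\varepsilon_i\Phi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
We adapt Drinfeld's uniqueness argument \cite{Dr1}; compare \cite{LM,Les1}. It serves only for identifying the form of $\log R$, and we may use complex coefficients. The facts which are needed are stated in \ref{facts}.

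We claim that for every $n\geq2$ there are a symmetric two-leg series $\beta'=t+\cdots$ and a solution $(\exp(t/2),\Phi')$ of (\ref{pent})--(\ref{sym}) such that
\[
R=\exp(\beta'/2)\quad\text{and}\quad\Phi=\Psi_{\beta'}(\Phi')\qquad\text{in degrees less than }n.
\]
The conditions $\varepsilon_i\Phi'=1$ exclude terms of degree one. So for $n=2$ we can take $\beta'=t$ and the Knizhnik--Zamolodchikov associator.

Assume the claim for $n$. The pair $(\exp(\beta'/2),\Psi_{\beta'}(\Phi'))$ solves (\ref{pent})--(\ref{sym}). Let $r$ and $\psi$ be the degree $n$ parts of $R-\exp(\beta'/2)$ and $\Phi-\Psi_{\beta'}(\Phi')$. Subtracting the equations of the two pairs, we obtain $d\psi=0$, $\psi^{3,2,1}=-\psi$, $\varepsilon_i\psi=0$, $r^{2,1}=r$ and
\[
r^{12,3}-r^{1,3}-r^{2,3}=\psi^{3,1,2}-\psi^{1,3,2}+\psi^{1,2,3}=\psi^{1,2,3}+\psi^{2,3,1}+\psi^{3,1,2}.
\]
The left hand side is symmetric in the strands $1$ and $2$, while the right hand side is totally antisymmetric. Hence both vanish.

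By (F1), $r$ is a two-leg element. By (F2), $\psi=df$ for some $f$ of degree $n$. Since $(df)^{3,2,1}=-d(f^{2,1})$, we may replace $f$ with its symmetric part. The equality $\varepsilon_2\,df=0$ says that $\varepsilon_2f$ on one strand equals $\varepsilon_1f$ on another; as $n>0$, both are zero. Now replace $\beta'$ with $\beta'+2r$, and twist $\Phi'$ by $1+f$ as in (F3). The first change does not affect $\Psi_{\beta'}(\Phi')$ up to degree $n$, because $\Phi'$ has no term of degree one. The second change adds $df$ in degree $n$. This proves the claim for $n+1$.

It follows that $\beta=2\log R$ is a symmetric two-leg series, and it has rational coefficients. By (F4), $\Psi=\Psi_\beta$ is an automorphism which commutes with all the operations in (\ref{pent})--(\ref{sym}) and with the coproduct. It maps $\exp(t/2)$ to $R$. Therefore $\Psi^{-1}(\Phi)$ is a rational associator. As $\beta$ is odd, $\Psi$ preserves the parity of the degree, and $\mathrm{Id}-\Psi$ kills the constants and raises the degree by at least two. So $\Psi^{-1}(\Phi)$ is even and is given by (\ref{rat}).
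\end{proof}

\appendix
\section{Basics on Jacobi diagrams}\label{basics}

\begin{para}{\bf Definitions.}
We refer to \cite{BN1,BN2,LM} for details. A \emph{Jacobi diagram} on $p$ upward strands is a graph with univalent and trivalent vertices, each component having a leg. The legs are attached at distinct points of the strands, up to isotopy, and the half-edges at each trivalent vertex are cyclically ordered. The space $\A_p$ is the degree completion of the $\Q$-span of these diagrams modulo three relations.

(AS) Reversing one cyclic order changes the sign.

(IHX) Consider two adjacent vertices with half-edges $(\al_1,\al_2,e)$ and $(e,\al_3,\al_4)$. The three diagrams obtained by permuting $\al_1,\al_2,\al_3$ cyclically have sum zero.

(STU) Let $T_{12}$ have two consecutive legs $\al_1$ and $\al_2$ on a strand, $\al_1$ being the upper one, and let $T_{21}$ have them in the opposite order. Let $S$ have instead a vertex with half-edges $(\al_1,\al_2,e)$, where $e$ ends on the strand. Then
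\begin{equation}\label{STU}
T_{12}-T_{21}=S.
\end{equation}

By (\ref{STU}), every diagram expands into \emph{chord diagrams}, which have no trivalent vertex. The product $AB$ puts $A$ above $B$. The coproduct is the sum of all the ways of sharing the components of the graph between two factors. The operator $\varepsilon_i$ deletes the $i$-th strand and kills the diagrams having a leg on it. \emph{Doubling} a strand gives the sum of all the distributions of its legs between two copies. The superscripts name the strands, so that $\Phi^{3,1,2}$ is $\Phi$ with its successive strands named $3,1,2$. A group such as $12$ denotes a doubled strand, and a name which does not appear denotes an empty strand.

A \emph{two-leg} series is a series in $\A_2$ of diagrams having exactly one leg on each strand. For $f\in\A_2$ and $\psi\in\A_3$, set
\begin{align*}
df&=f^{2,3}-f^{12,3}+f^{1,23}-f^{1,2},\\
d\psi&=\psi^{2,3,4}-\psi^{12,3,4}+\psi^{1,23,4}-\psi^{1,2,34}+\psi^{1,2,3}.
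\end{align*}
\end{para}

\begin{para}{\bf Known facts.}\label{facts}
They hold over any field of characteristic zero, and they are used only in the proof of Theorem \ref{normal}.

(F1) Symmetrizing the legs identifies $\A_p$ with the space of graphs with coloured legs modulo AS and IHX, and doubling becomes the sum over recolourings \cite{BN1,BN3}. Consequently, a symmetric $r\in\A_2$ with $r^{12,3}=r^{1,3}+r^{2,3}$ is a two-leg series. Indeed, after merging the colours $1$ and $2$, the part of $r$ having $m$ legs of the first colour is multiplied by $2^m$ on the left and by $2$ on the right.

(F2) If $\psi\in\A_3$ satisfies $d\psi=0$ and its total antisymmetrization vanishes, then $\psi=df$ for some $f\in\A_2$. Through (F1), this is the computation of the cobar cohomology of a symmetric coalgebra \cite{Dr1,BN2,LM}.

(F3) Let $(\exp(t/2),\Phi')$ solve (\ref{pent})--(\ref{sym}), and let $G\in\A_2$ be symmetric with $\varepsilon_1G=\varepsilon_2G=1$. Then the \emph{twist}
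\[
G^{2,3}\,G^{1,23}\,\Phi'\,(G^{12,3})^{-1}(G^{1,2})^{-1}
\]
solves the same equations with the same $R=\exp(t/2)$ \cite{Dr1,LM}.

(F4) Let $\beta=t+\cdots$ be a symmetric two-leg series. Replacing each chord with $\beta$ induces a well-defined linear automorphism $\Psi_\beta$ of every $\A_p$ \cite{Les1}. One sees on chord diagrams that it commutes with the product and with doubling, adding, deleting and permuting strands. It also commutes with the coproduct: a component with a single leg is zero, so $\beta$ is a series of connected graphs.
\end{para}

\end{document}
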